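\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage{enumitem}
\setlist[enumerate,1]{label=\textup{(\arabic*)}}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}

\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\newcommand{\braket}[2]{\langle#1\mid#2\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\supp}{supp}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Comp}{\mathbb K}
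\newcommand{\Cst}{\mathrm C^*}
\newcommand{\Cont}{\mathrm C}
\newcommand{\Contb}{\mathrm C_\mathrm b}
\newcommand{\Contc}{\mathrm C_\mathrm c}
\newcommand{\K}{\mathrm K}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\diff}{\mathrm d}
\newcommand{\EG}{\mathcal EG}
\newcommand{\CI}{\langle\mathcal{CI}\rangle}
\newcommand{\Asy}{\mathfrak A}
\newcommand{\defeq}{\mathrel{\vcentcolon=}}
\newcommand{\into}{\rightarrowtail}
\newcommand{\prto}{\twoheadrightarrow}

\begin{document}

\title[The Baum--Connes conjecture for amenable actions]{On the Baum--Connes conjecture for amenable actions on noncommutative C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove the Baum--Connes conjecture with coefficients in any amenable action on a separable, unital \(\Cst\)-algebra.  The unit is not needed if the group embeds coarsely into Hilbert space, for instance, if it is exact.  In fact, these actions are equivariantly KK-equivalent to proper actions.  Let~\(G\) be a countable, torsion-free, exact group.  We deduce that its amenable, outer actions on a stable Kirchberg algebra are classified by bundles over~\(BG\).  We also show that a countable group has a unique amenable, outer action on~\(\mathcal O_2\) up to cocycle conjugacy if and only if it is exact and torsion-free.
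\end{abstract}
\maketitle

\section{Introduction}
\label{sec:introduction}

Higson and Kasparov~\cite{HK} have proven the Baum--Connes conjecture with arbitrary coefficients for all groups with the Haagerup property, and thus for all amenable groups.  Their proof gives more than an isomorphism of K-theory groups: any action of such a group~\(G\) on a separable \(\Cst\)-algebra is \(\KK^G\)-equivalent to a proper action.  Tu~\cite{Tu} has extended this to groupoids.  As a result, the same conclusion holds for an arbitrary group~\(G\) if the coefficient algebra is~\(\Cont_0(Z)\) for an amenable \(G\)-space~\(Z\), or an equivariant \(\Cont_0(Z)\)-algebra.  So for commutative coefficients, it is enough that the action is amenable.

Anantharaman-Delaroche~\cite{AD} has defined amenability also for actions on noncommutative \(\Cst\)-algebras.  This theory has been developed much further by Buss, Echterhoff and Willett~\cite{BEW} and by Ozawa and Suzuki~\cite{OS}.  One reason for the interest in it is Suzuki's discovery that non-amenable groups may act amenably on simple \(\Cst\)-algebras (see \cite{Suzuki:Simple, OS}).  Tu's theorem does not apply directly to such an action.  Indeed, a simple, equivariant \(\Cont_0(Z)\)-algebra lives over a fixed point in~\(Z\), and then~\(Z\) cannot be amenable unless~\(G\) is.  This raises the question whether the Baum--Connes conjecture holds with coefficients in a general amenable action.

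As far as I know, this question has been open even for exact groups and unital coefficient algebras.  The assembly map is known to be injective for all coefficients if~\(G\) embeds coarsely into Hilbert space (see \cite{Higson, STY, DL}).  Lafforgue~\cite{Lafforgue} has shown that it is bijective if~\(G\) is hyperbolic.  But his theorem does not produce \(\KK^G\)-equivalences, and these are what the classification of group actions requires.

Our main result is Theorem~\ref{the:main}.  It says that \emph{if a second countable, locally compact group~\(G\) embeds coarsely into Hilbert space, then any amenable action of~\(G\) on a separable \(\Cst\)-algebra is \(\KK^G\)-equivalent to a proper action}.  Hence the Baum--Connes conjecture holds with these coefficients.  The hypothesis covers all exact groups.  Only exact groups act amenably on non-zero, unital \(\Cst\)-algebras.  So the question above has a positive answer for unital coefficient algebras and all groups (Corollary~\ref{cor:BC}).  We do not settle the remaining case, where the algebra has no unit and the group has no coarse embedding.  We also show that crossed products for the actions in our theorem satisfy the Universal Coefficient Theorem if the crossed products by all compact subgroups do (Corollary~\ref{cor:UCT}).

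Our approach and its applications are guided by Meyer's article~\cite{Meyer}.  He replaces an action of a torsion-free, amenable group by a proper one, which amounts to a \(\Cst\)-algebra over the classifying space~\(BG\).  And he returns to Kirchberg algebras through a Toeplitz algebra construction that preserves the \(\KK^G\)-class.  Gabe and Szab\'o~\cite{GS} have since shown that amenable, outer actions of any countable group on stable Kirchberg algebras are cocycle conjugate once they are \(\KK^G\)-equivalent.  These two results together prove Izumi's conjecture in~\cite{Izumi}, which describes outer actions of torsion-free, amenable groups through principal bundles over~\(BG\).  The analytic half of this proof works for all countable groups.  The topological half uses the Higson--Kasparov Theorem and thus needs the Haagerup property.  For the same reason, the Haagerup property is assumed in the uniqueness theorem for amenable actions on strongly self-absorbing Kirchberg algebras in \cite[\S6]{GS}.

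Our theorem removes this restriction.  Let~\(G\) be countable, torsion-free and exact.  Then cocycle conjugacy classes of amenable, outer actions of~\(G\) on a stable Kirchberg algebra~\(A\) correspond bijectively to isomorphism classes of principal \(\Aut(A)\)-bundles over~\(BG\) (Theorem~\ref{the:classification}).  And~\(G\) has exactly one amenable, outer action on each strongly self-absorbing Kirchberg algebra, such as \(\mathcal O_2\) or~\(\mathcal O_\infty\) (Theorem~\ref{the:ssa}).  This applies, for instance, to all countable, torsion-free linear groups, including those with property~(T).

If~\(G\) is an infinite discrete group with property~(T), then the trivial action on~\(\C\) is not \(\KK^G\)-equivalent to a proper action.  So the proof has to use the coefficient algebra~\(A\).  Zimmer's definition of amenability in ergodic theory is a fixed point property for compact convex sets.  We prove a fixed point property in Kasparov theory: if~\(A\) is amenable and~\(G\) acts affinely on a compact, metrisable, convex set~\(X\), then the inclusion \(A\to A\otimes\Cont(X)\) is a \(\KK^G\)-equivalence.  This holds for all second countable, locally compact groups.  Then we choose~\(X\) so that Tu's theorem applies to it, as in Higson's work on the Novikov conjecture~\cite{Higson}.

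The fixed point property comes about as follows.  Amenability gives approximately central, approximately equivariant, positive maps from the affine functions on~\(X\) to~\(A\).  Such maps already occur in \cite{BEW, OS}.  They need not be multiplicative in any sense, so that they do not act on K-theory.  But the averages of a sufficiently sparse sequence of them have asymptotically commuting values, and this is enough to get an asymptotic morphism on \(A\otimes\Cont(X)\).  The same mechanism makes the macroscopic observables of a quantum mean field system commute (see~\cite{RW}).  A second use of amenability turns this asymptotic morphism into a class in~\(\KK^G\).

Throughout this article, \(G\) is a second countable, locally compact group with a left Haar measure.  A \emph{\(G\)-algebra} is a separable \(\Cst\)-algebra with a continuous action of~\(G\).  Tensor products are minimal and carry the diagonal action.  We write composition in~\(\KK^G\) in the same order as for maps.

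\section{A fixed point property for amenable actions}
\label{sec:fixed_point}

A \emph{convex \(G\)-space} is a non-empty, compact, metrisable, convex subset of a Hausdorff locally convex space, together with a continuous action of~\(G\) by affine maps.  This section is devoted to one result:

\begin{theorem}
  \label{the:fixed_point}
  Let~\((A,\alpha)\) be an amenable \(G\)-algebra and let~\(X\) be a convex \(G\)-space.  Then
  \[
    \iota_A\colon A\to A\otimes\Cont(X),\qquad a\mapsto a\otimes1,
  \]
  is a \(\KK^G\)-equivalence.
\end{theorem}

We first recall what amenability means.  For \(\xi,\eta\in\Contc(G,A)\), \(a,b\in A\) and \(g,h\in G\), let
\begin{gather*}
  \braket{\xi}{\eta}\defeq\int_G\xi(h)^*\eta(h)\,\diff h,\qquad
  \norm{\xi}\defeq\norm{\braket{\xi}{\xi}}^{1/2},\\
  (a\xi b)(h)\defeq a\xi(h)b,\qquad
  (g\xi)(h)\defeq\alpha_g(\xi(g^{-1}h)).
\end{gather*}
Then \(\braket{g\xi}{g\eta}=\alpha_g(\braket{\xi}{\eta})\) and \(g(a\xi b)=\alpha_g(a)(g\xi)\alpha_g(b)\).

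\begin{definition}
  \label{def:amenable}
  A \(G\)-algebra~\((A,\alpha)\) is \emph{amenable} if there is a sequence \(\xi_n\in\Contc(G,A)\) with \(\norm{\xi_n}\le1\) such that
  \begin{equation}
    \label{eq:amenable}
    \norm{\braket{\xi_n}{\xi_n}a-a}\to0,\qquad
    \norm{a\xi_n-\xi_na}\to0,\qquad
    \max_{g\in K}{}\norm{(g\xi_n-\xi_n)a}\to0
  \end{equation}
  for all \(a\in A\) and all compact subsets \(K\subseteq G\).
\end{definition}

This is the quasi-central approximation property.  It is equivalent to amenability in the sense of \cite{AD, BEW} by \cite[Theorem~3.2]{OS}; sequences suffice by our countability assumptions.  A bounded family of linear or bilinear maps that converges pointwise also converges uniformly on compact subsets.  We use this frequently.  For instance, the limits in~\eqref{eq:amenable} are uniform for~\(a\) in a compact subset of~\(A\).

We fix \(A\), \((\xi_n)\) and~\(X\) for the rest of this section.  Let \(D\defeq A\otimes\Cont(X)=\Cont(X,A)\) and let~\(\delta\) be the action on~\(D\).  We view~\(A\) as a subalgebra of~\(D\) through~\(\iota_A\).  Let~\(A^+\) be~\(A\) with a unit adjoined.

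\subsection{From positive maps to an asymptotic morphism}
\label{sec:averaging}

Let \(V\subseteq\Cont(X)\) be the separable, real Banach space of continuous affine functions \(X\to\R\).  It is invariant under the action \((gf)(x)\defeq f(g^{-1}x)\).  It contains the constants and separates the points of~\(X\).  Any positive, unital functional on~\(V\) is evaluation at a unique point of~\(X\): extend it to a probability measure and take the barycentre.

\begin{lemma}
  \label{lem:positive_maps}
  There are positive, unital, linear maps \(\theta_n\colon V\to A^+\) such that
  \begin{equation}
    \label{eq:theta}
    \norm{[\theta_n(f),a]}\to0,\qquad
    \max_{g\in K}{}\norm[\big]{a\cdot\bigl(\alpha_g(\theta_n(f))-\theta_n(gf)\bigr)}\to0
  \end{equation}
  for all \(f\in V\), \(a\in A\) and all compact subsets \(K\subseteq G\).
\end{lemma}

\begin{proof}
  Fix \(x_0\in X\).  For \(f\in V\), define \(\hat f\in\Contb(G)\) by \(\hat f(h)\defeq f(hx_0)\).  It acts on \(\Contc(G,A)\) by pointwise multiplication.  This commutes with the \(A\)-bimodule structure, and \(g(\hat f\xi)=\widehat{gf}\cdot(g\xi)\).  Let \(e_n\defeq\braket{\xi_n}{\xi_n}\) and
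  \[
    \theta_n(f)\defeq\braket{\xi_n}{\hat f\xi_n}+f(x_0)(1-e_n).
  \]
  This map is positive and unital, hence contractive.  Since \(\braket{\xi_n}{\hat fa\xi_n}=\braket{a^*\xi_n}{\hat f\xi_n}\), we get
  \[
    \bigl[\braket{\xi_n}{\hat f\xi_n},a\bigr]
    =\braket{\xi_n}{\hat f(\xi_na-a\xi_n)}+\braket{a^*\xi_n-\xi_na^*}{\hat f\xi_n}.
  \]
  We apply this to \(f\) and to~\(1\) and obtain
  \begin{equation}
    \label{eq:commutator}
    \norm{[\theta_n(f),a]}\le2\norm f\bigl(\norm{a\xi_n-\xi_na}+\norm{a^*\xi_n-\xi_na^*}\bigr).
  \end{equation}
  This gives the first limit in~\eqref{eq:theta}.

  Let \(\Delta_{n,g}\defeq\alpha_g(\theta_n(f))-\theta_n(gf)\).  Write \(a=b^*c\) with \(b,c\in A\).  Then
  \begin{multline*}
    b^*\Delta_{n,g}c
    =\braket{(g\xi_n)b}{\widehat{gf}\cdot(g\xi_n)c}-\braket{\xi_nb}{\widehat{gf}\cdot\xi_nc}
    \\+f(x_0)\,b^*\alpha_g\bigl((1-e_n)\alpha_g^{-1}(c)\bigr)-f(g^{-1}x_0)\,b^*(1-e_n)c.
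  \end{multline*}
  This goes to~\(0\) uniformly for \(g\in K\) by~\eqref{eq:amenable}.  So does
  \[
    [\Delta_{n,g},c]=\alpha_g\bigl([\theta_n(f),\alpha_g^{-1}(c)]\bigr)-[\theta_n(gf),c]
  \]
  by~\eqref{eq:commutator}.  The second limit in~\eqref{eq:theta} follows.
\end{proof}

For a \(\Cst\)-algebra~\(B\), let
\[
  \Asy B\defeq\Contb([1,\infty),B)\bigm/\Cont_0([1,\infty),B).
\]
We embed~\(B\) into~\(\Asy B\) using constant functions.  A \emph{path} from a \(\Cst\)-algebra~\(C\) to~\(B\) is a family of completely positive contractions \(\varphi_t\colon C\to B\) for \(t\ge1\), such that \(t\mapsto\varphi_t(c)\) is continuous for all \(c\in C\).  It induces a map \(C\to\Asy B\).  The path is \emph{asymptotically multiplicative} if this map is a \(^*\)-homomorphism.  If \(B\) and~\(C\) are \(G\)-algebras, we call the path \emph{equivariant} if each~\(\varphi_t\) is equivariant.  The next lemma is an easy variant of a result of Arveson~\cite{Arveson}.

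\begin{lemma}
  \label{lem:limit_of_paths}
  Let~\(C\) be separable.  Let \(\varphi_n\colon C\to\Asy B\) be maps that are induced by paths and converge pointwise to~\(\varphi\).  Then~\(\varphi\) is induced by a path.  If the given paths are equivariant, then this path may be chosen equivariant.
\end{lemma}

\begin{proof}
  Let~\((\varphi_{n,t})_{t\ge1}\) induce~\(\varphi_n\).  Let~\((c_j)\) be a dense sequence in~\(C\) and let \(b_j\in\Contb([1,\infty),B)\) represent~\(\varphi(c_j)\).  After passing to a subsequence, we find \(1<t_1<t_2<\dotsb\) with \(t_n\to\infty\) and \(\norm{\varphi_{n,t}(c_j)-b_j(t)}<1/n\) for \(j\le n\) and \(t\ge t_n\).  Let~\((\omega_n)_{n\ge1}\) be a partition of unity on~\([1,\infty)\) with \(\supp\omega_1\subseteq[1,t_3]\) and \(\supp\omega_n\subseteq[t_n,t_{n+2}]\) for \(n\ge2\).  The path \(\sum_n\omega_n(t)\varphi_{n,t}\) induces a contraction that agrees with~\(\varphi\) on all~\(c_j\), and hence everywhere.
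\end{proof}

The following proposition contains the main idea of the proof.

\begin{proposition}
  \label{pro:asymptotic}
  There is an asymptotically multiplicative path \(\varphi_t\colon D\to A\) such that
  \begin{equation}
    \label{eq:asymptotic}
    \lim_{t\to\infty}\varphi_t(a)=a,\qquad
    \lim_{t\to\infty}\max_{g\in K}{}\norm{\alpha_g(\varphi_t(d))-\varphi_t(\delta_g(d))}=0
  \end{equation}
  for all \(a\in A\), \(d\in D\) and all compact subsets \(K\subseteq G\).
\end{proposition}

\begin{proof}
  Let~\((f_i)\) be a dense sequence in~\(V\).  For fixed \(i,j,m\), the commutator \([\theta_n(f_i),\theta_m(f_j)]\) goes to~\(0\) for \(n\to\infty\) by~\eqref{eq:theta}.  So we may recursively pass to a subsequence of~\((\theta_n)\) and arrange that
  \begin{equation}
    \label{eq:sparse}
    \norm{[\theta_n(f_i),\theta_m(f_j)]}\le1/n\qquad\text{for }m<n\text{ and }i,j\le n.
  \end{equation}
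  For \(t\ge1\), we form the average
  \[
    \Theta_t(f)\defeq\frac1t\int_0^t\theta_{\lceil s\rceil}(f)\,\diff s.
  \]
  These maps \(V\to A^+\) are positive and unital and depend continuously on~\(t\).  They inherit both limits in~\eqref{eq:theta}, now for \(t\to\infty\).  Let \(\Theta\colon V\to\Asy(A^+)\) be the induced map.  Its values are self-adjoint and commute with~\(A\).

  We claim that they also commute with each other.  Fix \(i,j\) and \(N\ge\max\{i,j\}\).  Then
  \[
    [\Theta_t(f_i),\Theta_t(f_j)]
    =\frac1{t^2}\int_0^t\int_0^t[\theta_{\lceil r\rceil}(f_i),\theta_{\lceil s\rceil}(f_j)]\,\diff r\,\diff s.
  \]
  By~\eqref{eq:sparse}, the integrand has norm at most~\(1/N\) unless \(\lceil r\rceil=\lceil s\rceil\) or \(r,s\le N\).  This exceptional set has area at most \(t+N^2\).  Thus
  \[
    \norm{[\Theta_t(f_i),\Theta_t(f_j)]}\le\frac1N+2\norm{f_i}\norm{f_j}\frac{t+N^2}{t^2}.
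  \]
  We let \(t\to\infty\) and then \(N\to\infty\).  The claim follows because~\((f_i)\) is dense.

  So~\(\Theta(V)\) generates a commutative, unital \(\Cst\)-subalgebra \(\Cont(\Omega)\subseteq\Asy(A^+)\), which commutes with~\(A\).  If \(\omega\in\Omega\), then \(f\mapsto\Theta(f)(\omega)\) is a positive, unital functional on~\(V\), that is, a point in~\(X\).  The resulting map \(\Omega\to X\) is continuous because~\(V\) generates the topology of the compact space~\(X\).  It induces a unital \(^*\)-homomorphism \(\varrho\colon\Cont(X)\to\Cont(\Omega)\) that extends~\(\Theta\).  Hence there is a \(^*\)-homomorphism
  \[
    \varphi\colon D\to\Asy A,\qquad a\otimes f\mapsto a\varrho(f).
  \]

  Next we lift~\(\varphi\) to a path.  The Choi--Effros Theorem~\cite{CE} gives a path \(\varrho_t\colon\Cont(X)\to A^+\) that induces~\(\varrho\).  Let \(p_1,\dotsc,p_m\) be a partition of unity on~\(X\) and let \(x_j\in\supp p_j\).  The maps
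  \[
    D\to A,\qquad d\mapsto\sum_{j=1}^m\varrho_t(p_j)^{1/2}d(x_j)\varrho_t(p_j)^{1/2},
  \]
  form a path.  It induces the map \(d\mapsto\varphi\bigl(\sum_jd(x_j)\otimes p_j\bigr)\).  This converges pointwise to~\(\varphi\) when the diameters of the supports of the~\(p_j\) go to~\(0\).  By Lemma~\ref{lem:limit_of_paths}, \(\varphi\) is induced by a path~\((\varphi_t)\).  It is asymptotically multiplicative, and
  \begin{equation}
    \label{eq:on_generators}
    \lim_{t\to\infty}{}\norm{\varphi_t(a\otimes f)-a\Theta_t(f)}=0
  \end{equation}
  uniformly for \(a\) and~\(f\) in compact subsets of \(A\) and~\(V\).  The case \(f=1\) is the first limit in~\eqref{eq:asymptotic}.

  Let \(D_0\subseteq D\) be the set of all~\(d\) for which the second limit in~\eqref{eq:asymptotic} holds for all~\(K\).  This is a closed subspace.  It is a subalgebra because~\((\varphi_t)\) is asymptotically multiplicative uniformly on compact subsets.  Let \(a\in A\) and \(f\in V\).  By~\eqref{eq:on_generators}, the difference \(\alpha_g(\varphi_t(a\otimes f))-\varphi_t(\delta_g(a\otimes f))\) is asymptotic to
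  \[
    \alpha_g(a)\cdot\bigl(\alpha_g(\Theta_t(f))-\Theta_t(gf)\bigr),
  \]
  uniformly for \(g\in K\).  This goes to~\(0\) uniformly by~\eqref{eq:theta}.  So \(a\otimes f\in D_0\).  Then \(D_0=D\) by the Stone--Weierstra\ss{} Theorem.
\end{proof}

\subsection{From the asymptotic morphism to Kasparov theory}
\label{sec:to_KK}

The path above is only asymptotically equivariant.  We need exact equivariance to get a class in~\(\KK^G\).  We achieve this after stabilising with \(\Comp_G\defeq\Comp(L^2G)\), where~\(G\) acts through the left regular representation.

\begin{proposition}
  \label{pro:equivariant}
  There is an equivariant, asymptotically multiplicative path \(\Phi_t\colon D\otimes\Comp_G\to A\otimes\Comp_G\) with \(\lim_{t\to\infty}\Phi_t(x)=x\) for all \(x\in A\otimes\Comp_G\).
\end{proposition}

\begin{proof}
  Let~\((\varphi_t)\) be as in Proposition~\ref{pro:asymptotic}.  The path \((\varphi_t\otimes\id)\) has all the required properties except equivariance; it suffices to check this on elementary tensors.  By Lemma~\ref{lem:limit_of_paths}, it is enough to approximate the map \(D\otimes\Comp_G\to\Asy(A\otimes\Comp_G)\) that it induces by maps that are induced by equivariant paths.

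  We describe a dense subalgebra of \(D\otimes\Comp_G\) by integral kernels \(x\in\Contc(G\times G,D)\), and similarly for~\(A\).  The action on kernels is \((gx)(k,l)=\delta_g(x(g^{-1}k,g^{-1}l))\).  Uniform convergence of kernels with support in a fixed compact set implies norm convergence.

  Let \(\psi\colon D\to A\) be a completely positive contraction and let \(\xi\in\Contc(G,A)\) satisfy \(\norm\xi\le1\).  Let \(\psi^h\defeq\alpha_h\circ\psi\circ\delta_h^{-1}\) for \(h\in G\).  For a kernel~\(x\), define \(\psi^\xi(x)\in\Contc(G\times G,A)\) by
  \begin{equation}
    \label{eq:equivariantise}
    \psi^\xi(x)(k,l)\defeq\int_G(k\xi)(h)^*\cdot\psi^h(x(k,l))\cdot(l\xi)(h)\,\diff h.
  \end{equation}
  We have \((k\xi)(gh)=\alpha_g\bigl((g^{-1}k\xi)(h)\bigr)\) and \(\psi^{gh}\circ\delta_g=\alpha_g\circ\psi^h\).  So the substitution \(h\mapsto gh\) shows that \(\psi^\xi(gx)=g\psi^\xi(x)\).

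  We show that~\(\psi^\xi\) extends to a completely positive contraction.  Define a map of Hilbert \(A\)-modules
  \[
    W\colon L^2(G,A)\to L^2(G\times G,A),\qquad(W\eta)(h,l)\defeq(l\xi)(h)\eta(l).
  \]
  It is contractive because
  \[
    \braket{W\eta}{W\eta}=\int_G\eta(l)^*\alpha_l(\braket\xi\xi)\eta(l)\,\diff l\le\braket\eta\eta.
  \]
  It has the adjoint \((W^*\zeta)(k)=\int_G(k\xi)(h)^*\zeta(h,k)\,\diff h\).  If \(x\in D\otimes\Comp_G\), then \(h\mapsto(\psi^h\otimes\id)(x)\) is a bounded, continuous function \(G\to A\otimes\Comp_G\).  It acts on \(L^2(G\times G,A)\cong L^2(G,L^2(G,A))\) by pointwise application in the variable~\(h\).  Call this operator~\(\Psi(x)\).  The map~\(\Psi\) is a completely positive contraction, and \(\psi^\xi(x)=W^*\Psi(x)W\) for all kernels~\(x\).  Thus~\(\psi^\xi\) extends to an equivariant, completely positive contraction \(D\otimes\Comp_G\to A\otimes\Comp_G\).

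  Now take \(\psi=\varphi_t\).  Fix a kernel~\(x\) with support in \(K\times K\) for a compact subset \(K\subseteq G\).  Only \(k,l\in K\) and \(h\in K\cdot\supp\xi\) contribute to~\eqref{eq:equivariantise}.  For these, \((k\xi)(h)\), \((l\xi)(h)\) and~\(x(k,l)\) stay in compact subsets of \(A\) and~\(D\).  Hence \(\varphi_t^\xi(x)\) depends continuously on~\(t\).  By density, \((\varphi_t^\xi)\) is an equivariant path.  In addition, Proposition~\ref{pro:asymptotic} implies that
  \[
    (k\xi)(h)^*\varphi_t^h(x(k,l))(l\xi)(h)-\varphi_t\bigl((k\xi)(h)^*x(k,l)(l\xi)(h)\bigr)
  \]
  goes to~\(0\) for \(t\to\infty\), uniformly in \(h,k,l\).  Integration over~\(h\) gives
  \begin{equation}
    \label{eq:compare}
    \lim_{t\to\infty}{}\norm{\varphi_t^\xi(x)-(\varphi_t\otimes\id)(T_\xi x)}=0,\qquad
    (T_\xi x)(k,l)\defeq\braket{k\xi}{x(k,l)\cdot l\xi};
  \end{equation}
  here the inner product is taken in \(\Contc(G,D)\).

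  Finally, we take \(\xi=\xi_n\).  Let \(b\in A\).  Then \(\norm{b(k\xi_n)-(k\xi_n)b}=\norm{\alpha_k^{-1}(b)\xi_n-\xi_n\alpha_k^{-1}(b)}\).  So~\eqref{eq:amenable} implies \(\norm{b(k\xi_n)-\xi_nb}\to0\) uniformly for \(k\in K\).  Therefore, if \(b,c\in A\), then
  \[
    \lim_{n\to\infty}\braket{k\xi_n}{b^*c\cdot l\xi_n}
    =\lim_{n\to\infty}\braket{\xi_nb}{\xi_nc}=b^*c
  \]
  uniformly for \(k,l\in K\).  Since~\(\Cont(X)\) is central, it follows that the contractions \(d\mapsto\braket{k\xi_n}{d\cdot l\xi_n}\) on~\(D\) converge to the identity map on elementary tensors, uniformly for \(k,l\in K\).  Then they do so uniformly on compact subsets of~\(D\).  Hence \(T_{\xi_n}x\to x\) in norm.  Now~\eqref{eq:compare} gives
  \[
    \lim_{n\to\infty}\limsup_{t\to\infty}{}\norm{\varphi_t^{\xi_n}(x)-(\varphi_t\otimes\id)(x)}=0.
  \]
  This extends from kernels to all \(x\in D\otimes\Comp_G\) because all maps are contractive.  It is the approximation that we need.
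\end{proof}

It is well known that paths as in Proposition~\ref{pro:equivariant} define classes in~\(\KK^G\) (compare~\cite{Thomsen}).  We include the argument because we need to compute a composite.

\begin{proof}[Proof of Theorem~\textup{\ref{the:fixed_point}}]
  Let \(A'\defeq A\otimes\Comp_G\), \(D'\defeq D\otimes\Comp_G\) and
  \[
    E\defeq\Bigl\{(f,x)\in\Contb([1,\infty),A')\oplus D':\lim_{t\to\infty}{}\norm{f(t)-\Phi_t(x)}=0\Bigr\}.
  \]
  This is a \(G\)-invariant \(\Cst\)-subalgebra by Proposition~\ref{pro:equivariant}.  The second coordinate projection~\(q\) gives an extension
  \[
    \Cont_0([1,\infty),A')\into E\prto D'.
  \]
  The map \(x\mapsto\bigl((\Phi_t(x))_t,x\bigr)\) is an equivariant, completely positive, contractive section.  In particular, \(E\) is separable and the action on it is continuous.  Extensions with such a section give exact triangles in~\(\KK^G\) (see \cite[\S2]{MN}).  Here the kernel is equivariantly contractible.  So~\(q\) is a \(\KK^G\)-equivalence.

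  Let \(j\colon A'\to E\) map~\(x\) to \((x,x)\), where the first entry is a constant function.  Let \(\varepsilon\colon E\to A'\) map \((f,x)\) to~\(f(1)\).  These are equivariant \(^*\)-homomorphisms with \(q\circ j=\iota_A\otimes\id\) and \(\varepsilon\circ j=\id\).  Thus \(\varepsilon\circ q^{-1}\) is left inverse to \(\iota_A\otimes\id\) in~\(\KK^G\).  Since~\(\Comp_G\) is \(\KK^G\)-equivalent to~\(\C\), there is \(r\in\KK^G(D,A)\) with \(r\circ\iota_A=\id_A\).

  A version of Atiyah's rotation trick shows that~\(r\) is also a right inverse.  The two projections \(X\times X\to X\) are equivariantly homotopic through the maps \((x,y)\mapsto(1-s)x+sy\).  So \(\iota_D\) and \(\iota_A\otimes\id_{\Cont(X)}\) are equal in \(\KK^G(D,D\otimes\Cont(X))\).  The maps~\(\iota_B\) for \(G\)-algebras~\(B\) form a natural transformation on~\(\KK^G\) because the exterior product is a bifunctor.  Hence
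  \[
    \iota_A\circ r=(r\otimes\id_{\Cont(X)})\circ\iota_D=(r\circ\iota_A)\otimes\id_{\Cont(X)}=\id_D.\qedhere
  \]
\end{proof}

\section{Replacing amenable actions by proper actions}
\label{sec:proper}

A \(G\)-algebra is \emph{proper} if it is an equivariant \(\Cont_0(Z)\)-algebra for a second countable, locally compact, proper \(G\)-space~\(Z\).  Proper \(G\)-algebras are amenable (see~\cite{BEW}).  Coarse embeddings of~\(G\) refer to a proper, left invariant metric that defines its topology.  Exact groups admit amenable actions on compact spaces~\cite{BCL} and therefore embed coarsely into Hilbert space~\cite{DL}.  So do groups with the Haagerup property.  We need the following known result.

\begin{theorem}[\cite{Tu, Higson, STY, DL}]
  \label{the:Tu}
  Assume that~\(G\) embeds coarsely into Hilbert space.  Then there are a convex \(G\)-space~\(X\) and a nuclear, proper \(G\)-algebra~\(\mathcal P\) that is \(\KK^G\)-equivalent to~\(\Cont(X)\).
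\end{theorem}

We recall how the references combine to give this.  A coarse embedding yields a compact, metrisable \(G\)-space~\(Y\) and a continuous, proper function~\(\psi\) of conditionally negative type on the groupoid \(G\ltimes Y\).  This is shown in~\cite{STY} for discrete groups and in~\cite{DL} in general.  Let \(X\defeq\Prob(Y)\).  Then \((g,\mu)\mapsto\int_Y\psi(g,y)\,\diff\mu(y)\) is a function of the same kind on \(G\ltimes X\).  So this groupoid acts properly on a continuous field of affine Euclidean spaces.  For such a groupoid, Tu~\cite{Tu} builds a nuclear, proper \(G\ltimes X\)-algebra that is \(\KK^{G\ltimes X}\)-equivalent to~\(\Cont(X)\).  It remains to forget the \(\Cont(X)\)-algebra structure.

Let~\(\CI\) be the localising subcategory of~\(\KK^G\) generated by the \(G\)-algebras that are induced from compact subgroups.  Let~\(\EG\) be a second countable, locally compact, universal proper \(G\)-space (see~\cite{KS}).  Let \(p^*\colon\KK^G\to\KK^{G\ltimes\EG}\) be the functor \(A\mapsto\Cont_0(\EG)\otimes A\).  We quote four facts from the work of Meyer and Nest.

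\begin{theorem}[{\cite[\S\S4, 7 and~9]{MN}}]
  \label{the:MN}
  The category~\(\CI\) has the following properties.
  \begin{enumerate}
  \item\label{en:MN_proper} It contains all proper \(G\)-algebras.
  \item\label{en:MN_detect} An arrow in~\(\CI\) is invertible if it is invertible in~\(\KK^H\) for all compact subgroups \(H\subseteq G\).
  \item\label{en:MN_EG} If \(A\in\CI\), then \(p^*\colon\KK^G(A,B)\to\KK^{G\ltimes\EG}(p^*A,p^*B)\) is bijective for all \(G\)-algebras~\(B\).
  \item\label{en:MN_Dirac} The localising subcategory generated by \(\Cont_0(G/H)\) for compact subgroups \(H\subseteq G\) contains an object~\(\mathsf P\) such that \(A\otimes\mathsf P\) is \(\KK^G\)-equivalent to~\(A\) for all \(A\in\CI\).
  \end{enumerate}
\end{theorem}

\begin{theorem}
  \label{the:main}
  Assume that~\(G\) embeds coarsely into Hilbert space.  Let~\(X\) be as in Theorem~\textup{\ref{the:Tu}}.  For a \(G\)-algebra~\(A\), the following are equivalent:
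  \begin{enumerate}
  \item\label{en:main_amenable} \(A\) is \(\KK^G\)-equivalent to an amenable \(G\)-algebra;
  \item\label{en:main_iota} \(\iota_A\colon A\to A\otimes\Cont(X)\) is a \(\KK^G\)-equivalence;
  \item\label{en:main_proper} \(A\) is \(\KK^G\)-equivalent to a proper \(G\)-algebra;
  \item\label{en:main_CI} \(A\in\CI\).
  \end{enumerate}
\end{theorem}

\begin{proof}
  The maps~\(\iota_A\) form a natural transformation between two triangulated functors that commute with countable direct sums.  So the objects that satisfy~\ref{en:main_iota} form a localising subcategory.  It contains the amenable \(G\)-algebras by Theorem~\ref{the:fixed_point}.  Thus~\ref{en:main_amenable} implies~\ref{en:main_iota}.  The generators of~\(\CI\) are proper and hence amenable.  Thus~\ref{en:main_CI} implies~\ref{en:main_iota} as well.  If~\ref{en:main_iota} holds, then~\(A\) is \(\KK^G\)-equivalent to \(A\otimes\mathcal P\), which is proper.  So~\ref{en:main_iota} implies~\ref{en:main_proper}.  And~\ref{en:main_proper} implies~\ref{en:main_amenable} because proper actions are amenable, and it implies~\ref{en:main_CI} by Theorem~\ref{the:MN}.\ref{en:MN_proper}.
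\end{proof}

\begin{corollary}
  \label{cor:BC}
  Let~\(A\) be an amenable \(G\)-algebra.  Assume that~\(A\) is unital or that~\(G\) embeds coarsely into Hilbert space.  Then the Baum--Connes assembly map
  \[
    \K_*^{\mathrm{top}}(G,A)\to\K_*(A\rtimes_{\mathrm r}G)
  \]
  is an isomorphism.
\end{corollary}

\begin{proof}
  We may assume \(A\neq0\).  If~\(A\) is unital, then~\(G\) is exact by \cite[\S3]{OS}.  So~\(G\) embeds coarsely into Hilbert space in both cases.  By Theorem~\ref{the:main}, \(A\) is \(\KK^G\)-equivalent to a proper \(G\)-algebra.  The assembly map is natural on~\(\KK^G\), and it is invertible for proper coefficients by~\cite{CEM}.
\end{proof}

\begin{corollary}
  \label{cor:detect}
  Assume that~\(G\) embeds coarsely into Hilbert space.  Let \(A\) and~\(B\) be amenable \(G\)-algebras.  Then \(f\in\KK^G(A,B)\) is invertible if and only if it is invertible in~\(\KK^H\) for all compact subgroups \(H\subseteq G\).
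\end{corollary}

\begin{proof}
  Both algebras belong to~\(\CI\) by Theorem~\ref{the:main}.  So Theorem~\ref{the:MN}.\ref{en:MN_detect} applies.
\end{proof}

For finite cyclic groups~\(H\) of squarefree order and actions in the equivariant bootstrap class, the criterion may be checked with the Universal Coefficient Theorem of Meyer and Nadareishvili~\cite{MNa}.

The full and reduced crossed products of an amenable action are equal (see~\cite{BEW}).  So we simply write \(A\rtimes G\).

\begin{corollary}
  \label{cor:UCT}
  Assume that~\(G\) embeds coarsely into Hilbert space and let~\(A\) be an amenable \(G\)-algebra.  If \(A\rtimes H\) belongs to the bootstrap class for all compact subgroups \(H\subseteq G\), then so does \(A\rtimes G\).
\end{corollary}

\begin{proof}
  The \(G\)-algebras~\(B\) for which \((A\otimes B)\rtimes G\) is in the bootstrap class form a localising subcategory of~\(\KK^G\).  It contains \(\Cont_0(G/H)\) for compact~\(H\) because \((A\otimes\Cont_0(G/H))\rtimes G\) is Morita--Rieffel equivalent to \(A\rtimes H\).  So it contains the object~\(\mathsf P\) in Theorem~\ref{the:MN}.\ref{en:MN_Dirac}.  And \(A\otimes\mathsf P\) is \(\KK^G\)-equivalent to~\(A\) by Theorem~\ref{the:main}.
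\end{proof}

In particular, the bootstrap class is closed under crossed products for amenable actions of countable, torsion-free, exact groups.

\section{Actions of torsion-free groups on Kirchberg algebras}
\label{sec:Kirchberg}

From now on, \(G\) is countable and discrete.  A \emph{Kirchberg algebra} is a separable, nuclear, simple, purely infinite \(\Cst\)-algebra; it need not be in the bootstrap class.  An action~\(\alpha\) is \emph{outer} if~\(\alpha_g\) is outer for all \(g\neq1\).  We use two known theorems.  The first one rests on the Toeplitz algebra construction of Pimsner and Kumjian.  This is applied to general actions in \cite[Theorem~2.1]{Meyer}, and Ozawa and Suzuki show that it preserves amenability.

\begin{theorem}[{\cite[Theorem~6.1]{OS}; see also \cite[\S3]{GS}}]
  \label{the:range}
  Let~\(C\) be a non-zero, nuclear, amenable \(G\)-algebra.  There are a stable Kirchberg algebra~\(B\) with an amenable, outer action of~\(G\) and an equivariant embedding \(C\to B\) that is a \(\KK^G\)-equivalence.
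\end{theorem}

\begin{theorem}[{\cite[Theorem~6.2]{GS}}]
  \label{the:GS}
  Let \(A\) and~\(B\) be Kirchberg algebras with amenable, outer actions of~\(G\).  Let \(f\in\KK^G(A,B)\) be invertible.  Assume either that \(A\) and~\(B\) are stable, or that they are unital and that~\(f\) maps the class of the unit map in \(\KK^G(\C,A)\) to that in \(\KK^G(\C,B)\).  Then~\(f\) is the class of a cocycle conjugacy.
\end{theorem}

\subsection{Classification by bundles}
\label{sec:bundles}

Let~\(G\) be torsion-free and let \(BG\defeq\EG/G\).  Pulling back to~\(\EG\) is an equivalence of categories \(\KK^{BG}\simeq\KK^{G\ltimes\EG}\) by \cite[Proposition~3.6]{Meyer}.  So we may view~\(p^*\) as a functor
\[
  F\colon\KK^G\to\KK^{BG}.
\]
It maps~\(A\) to the locally trivial bundle \(\EG\times_GA\); we identify a bundle with its algebra of \(\Cont_0\)-sections.  Fix a base point in~\(\EG\).  It identifies~\(A\) with a fibre of~\(F(A)\), and the composite of~\(F\) with evaluation at this fibre is the forgetful functor \(\KK^G\to\KK\).  The following proof adapts those of \cite[Proposition~3.4 and Theorem~3.7]{Meyer}.

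\begin{proposition}
  \label{pro:bundles}
  Let~\(G\) be a countable, torsion-free group that embeds coarsely into Hilbert space.  Then~\(F\) is an equivalence between the full subcategory of nuclear, amenable \(G\)-algebras in~\(\KK^G\) and the full subcategory of locally trivial bundles with nuclear fibres in~\(\KK^{BG}\).
\end{proposition}

\begin{proof}
  The functor~\(F\) is fully faithful on amenable \(G\)-algebras by Theorems \ref{the:main} and~\ref{the:MN}.\ref{en:MN_EG}.  Take a locally trivial bundle over~\(BG\) with separable, nuclear fibres and let~\(\mathcal B\) be its pull-back to~\(\EG\).  We must find a nuclear, amenable \(G\)-algebra~\(C\) such that~\(p^*C\) is \(\KK^{G\ltimes\EG}\)-equivalent to~\(\mathcal B\).

  Let \(X\) and~\(\mathcal P\) be as in Theorem~\ref{the:Tu}.  The universal property of~\(\EG\) makes~\(\mathcal P\) an equivariant \(\Cont_0(\EG)\)-algebra.  Let \(C\defeq\mathcal B\otimes_{\EG}\mathcal P\) be the restriction of \(\mathcal B\otimes\mathcal P\) to the diagonal in \(\EG\times\EG\).  It is nuclear and proper, hence amenable.

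  The projections \(p_1,p_2\colon\EG\times\EG\to\EG\) are equivariantly homotopic.  So they induce homotopic maps from the paracompact space \((\EG\times\EG)/G\) to~\(BG\).  The two pull-backs of our bundle along these maps are isomorphic.  Equivalently, \(p_1^*\mathcal B\) and~\(p_2^*\mathcal B\) are equivariantly isomorphic.  This gives isomorphisms
  \[
    p^*C\cong p_2^*\mathcal B\otimes_{\EG\times\EG}p_2^*\mathcal P
    \cong p_1^*\mathcal B\otimes_{\EG\times\EG}p_2^*\mathcal P
    \cong\mathcal B\otimes\mathcal P
  \]
  of \(G\ltimes\EG\)-algebras, where~\(\Cont_0(\EG)\) always acts through the first coordinate.  And \(\mathcal B\otimes\mathcal P\) is \(\KK^{G\ltimes\EG}\)-equivalent to \(\mathcal B\otimes\Cont(X)\).

  Choose \(x_0\in X\) and a cut-off function \(c\colon\EG\to[0,1]\), so that the translates of~\(c\) form a locally finite partition of unity.  Then
  \[
    \sigma\colon\EG\to X,\qquad z\mapsto\sum_{g\in G}c(g^{-1}z)\cdot gx_0,
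  \]
  is continuous and equivariant.  The maps \((z,x)\mapsto(z,(1-s)x+s\sigma(z))\) for \(s\in[0,1]\) form a proper, equivariant deformation retraction over~\(\EG\) from \(\EG\times X\) onto the graph of~\(\sigma\).  Thus \(\mathcal B\otimes\Cont(X)\) is \(G\ltimes\EG\)-equivariantly homotopy equivalent to~\(\mathcal B\).
\end{proof}

Locally trivial bundles with fibre~\(A\) are equivalent to principal \(\Aut(A)\)-bundles.  We call a cocycle conjugacy between two actions \(\alpha\) and~\(\beta\) on~\(A\) \emph{\(\KK\)-trivial} if the underlying automorphism has the class~\(1\) in \(\KK(A,A)\).  An isomorphism \(F(A,\alpha)\cong F(A,\beta)\) is \emph{\(\KK\)-trivial} if this holds for its restriction to the fibre at the base point.

\begin{theorem}
  \label{the:classification}
  Let~\(G\) be a countable, torsion-free group that embeds coarsely into Hilbert space, and let~\(A\) be a stable Kirchberg algebra.  Then \(\alpha\mapsto F(A,\alpha)\) induces a bijection from the set of cocycle conjugacy classes of amenable, outer actions of~\(G\) on~\(A\) onto the set of isomorphism classes of principal \(\Aut(A)\)-bundles over~\(BG\).  Two such actions are \(\KK\)-trivially cocycle conjugate if and only if their bundles are \(\KK\)-trivially isomorphic.
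\end{theorem}

\begin{proof}
  Any \(\KK^{BG}\)-equivalence between two locally trivial bundles with fibre~\(A\) is the class of a bundle isomorphism.  This is a case of Kirchberg's Classification Theorem (see \cite[Folgerung~4.3]{Kirchberg} and~\cite{Gabe}).  Its hypotheses are verified in the proof of \cite[Theorem~3.10]{Meyer}, and that step does not use the amenability of~\(G\).

  Let \(\alpha\) and~\(\beta\) be amenable, outer actions on~\(A\) and let \(y\in\KK(A,A)\).  By Theorem~\ref{the:GS}, \(y\) comes from a cocycle conjugacy if and only if it lifts to a \(\KK^G\)-equivalence from \((A,\alpha)\) to~\((A,\beta)\).  By Proposition~\ref{pro:bundles}, this happens if and only if~\(y\) is the fibre at the base point of a \(\KK^{BG}\)-equivalence from \(F(A,\alpha)\) to \(F(A,\beta)\).  And we may replace this equivalence by a bundle isomorphism.  So our map is well defined and injective.  The case \(y=1\) is the last statement in the theorem.

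  Now let~\(\mathcal A\) be a locally trivial bundle with fibre~\(A\).  By Proposition~\ref{pro:bundles}, it is \(\KK^{BG}\)-equivalent to~\(F(C)\) for a nuclear, amenable \(G\)-algebra~\(C\).  We may add the summand \(\Cont_0(G)\otimes\mathcal O_2\) to ensure \(C\neq0\).  Theorem~\ref{the:range} allows us to replace~\(C\) by a stable Kirchberg algebra~\(B\) with an amenable, outer action.  Evaluation at the base point shows that~\(B\) is \(\KK\)-equivalent to~\(A\).  So \(B\cong A\) by the Kirchberg--Phillips Theorem~\cite{Phillips}.  Then the \(\KK^{BG}\)-equivalence between \(F(B)\) and~\(\mathcal A\) lifts to an isomorphism.  This proves surjectivity.
\end{proof}

\subsection{Strongly self-absorbing algebras}
\label{sec:ssa}

The following theorem is proven in \cite[\S6]{GS} for groups that also have the Haagerup property.  Given Corollary~\ref{cor:detect}, the same line of argument works in general.

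\begin{theorem}
  \label{the:ssa}
  Let~\(G\) be a countable, torsion-free, exact group and let~\(\mathcal D\) be a strongly self-absorbing Kirchberg algebra.  Up to cocycle conjugacy, there is exactly one amenable, outer action of~\(G\) on~\(\mathcal D\).
\end{theorem}

\begin{proof}
  We first note a unital variant of Theorem~\ref{the:range}.  Let \(e\in C\) be a non-zero, invariant projection.  Then~\(eBe\) is a unital Kirchberg algebra.  The action on it is again amenable and outer, and the inclusion \(eBe\to B\) is a \(\KK^G\)-equivalence.

  Since~\(G\) is exact, it acts amenably on a compact, metrisable space~\(Y\), and then also on \(X\defeq\Prob(Y)\) (see \cite{BCL, Higson}).  We take \(C\defeq\mathcal D\otimes\Cont(X)\) with the trivial action on~\(\mathcal D\), and \(e\defeq1\).  Since~\(X\) is contractible, the unital embedding \(\mathcal D\to eBe\) is a \(\KK\)-equivalence.  So \(eBe\cong\mathcal D\) by the Kirchberg--Phillips Theorem.  This proves existence.

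  Let \(\alpha\) and~\(\beta\) be amenable, outer actions on~\(\mathcal D\).  The action \(\alpha\otimes\beta\) is amenable; use the sequence \(\xi_n\otimes1\).  The two factor embeddings
  \[
    (\mathcal D,\alpha)\to(\mathcal D\otimes\mathcal D,\alpha\otimes\beta)\leftarrow(\mathcal D,\beta)
  \]
  are unital and equivariant.  They are \(\KK\)-equivalences because they are asymptotically unitarily equivalent to isomorphisms (see~\cite{DW}).  Since~\(G\) is torsion-free, they are \(\KK^G\)-equivalences by Corollary~\ref{cor:detect}.  The resulting equivalence from \((\mathcal D,\alpha)\) to \((\mathcal D,\beta)\) preserves the classes of the unit maps.  So it lifts to a cocycle conjugacy by Theorem~\ref{the:GS}.
\end{proof}

Neither assumption on the group may be dropped:

\begin{corollary}
  \label{cor:O2}
  A countable group has exactly one amenable, outer action on~\(\mathcal O_2\) up to cocycle conjugacy if and only if it is exact and torsion-free.
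\end{corollary}

\begin{proof}
  One direction is Theorem~\ref{the:ssa}.  A group that is not exact has no amenable action on~\(\mathcal O_2\) by \cite[\S3]{OS}.  Let~\(G\) be exact and let \(H\subseteq G\) be a subgroup of prime order.  There is an action of~\(H\) on \(S\defeq\mathcal O_2\otimes\Comp(\ell^2\mathbb N)\) with \(\K_*(S\rtimes H)\neq0\) (see \cite[\S7.3]{Meyer}).  Let~\(X\) be as in the previous proof and let
  \[
    C_0\defeq\mathcal O_2\otimes\Cont(X),\qquad C_1\defeq C_0\oplus\Ind_H^GS.
  \]
  Both are nuclear, amenable and non-equivariantly \(\KK\)-equivalent to~\(0\).  We apply the unital variant of Theorem~\ref{the:range} to them, where~\(e\) is the unit of~\(C_0\).  This gives two amenable, outer actions on~\(\mathcal O_2\), which are \(\KK^G\)-equivalent to \(C_0\) and~\(C_1\).  Their crossed products have the K-theory \(0\) and \(\K_*(S\rtimes H)\), respectively.  So they are not cocycle conjugate.
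\end{proof}

\begin{example}
  Let~\(G\) be a torsion-free subgroup of finite index in \(\mathrm{SL}_n(\Z)\) with \(n\ge3\).  It is exact because it is linear (see~\cite{GHW}).  So it has unique amenable, outer actions on \(\mathcal O_2\) and~\(\mathcal O_\infty\).  Any amenable action of~\(G\) on~\(\mathcal O_2\) is \(\KK^G\)-equivalent to~\(0\) by Corollary~\ref{cor:detect}.  Since~\(G\) has property~(T), the map \(\K_0(\Cst(G))\to\K_0(\Cst_{\mathrm r}(G))\) is not injective.  Hence~\(\C\) is not \(\KK^G\)-equivalent to an amenable \(G\)-algebra.  So the unit map from~\(\C\) to~\(\mathcal O_\infty\) with its amenable action is a \(\KK\)-equivalence, but not a \(\KK^G\)-equivalence.  Thus Corollary~\ref{cor:detect} fails if only one of the two actions is amenable.
\end{example}

\begin{example}
  Let~\(G\) be a torsion-free, cocompact lattice in \(\mathrm{PGL}_3(\Q_p)\).  This is another exact group with property~(T).  The Bruhat--Tits building is a model for~\(\EG\), so that~\(BG\) is a finite complex of dimension~\(2\).  Let \(A\defeq\mathcal O_\infty\otimes\Comp(\ell^2\mathbb N)\).  Then \(\pi_0(\Aut(A))\cong\Aut(\K_0(A))=\{\pm1\}\) and \(\pi_1(\Aut(A))=0\) by~\cite{DP}.  So principal \(\Aut(A)\)-bundles over~\(BG\) are classified by homomorphisms \(G\to\{\pm1\}\).  By Theorem~\ref{the:classification}, any action of~\(G\) on \(\K_0(A)=\Z\) lifts to an amenable, outer action on~\(A\), and this lifting is unique up to cocycle conjugacy.
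\end{example}

\begin{thebibliography}{99}

\bibitem{AD} C. Anantharaman-Delaroche, \emph{Syst\`emes dynamiques non commutatifs et moyennabilit\'e}, Math. Ann. \textbf{279} (1987), 297--315.

\bibitem{Arveson} W. Arveson, \emph{Notes on extensions of \(C^*\)-algebras}, Duke Math. J. \textbf{44} (1977), 329--355.

\bibitem{BCL} J. Brodzki, C. Cave, and K. Li, \emph{Exactness of locally compact groups}, Adv. Math. \textbf{312} (2017), 209--233.

\bibitem{BEW} A. Buss, S. Echterhoff, and R. Willett, \emph{Amenability and weak containment for actions of locally compact groups on \(C^*\)-algebras}, Mem. Amer. Math. Soc. \textbf{301} (2024).

\bibitem{CEM} J. Chabert, S. Echterhoff, and R. Meyer, \emph{Deux remarques sur l'application de Baum--Connes}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{332} (2001), 607--610.

\bibitem{CE} M.-D. Choi and E. G. Effros, \emph{The completely positive lifting problem for \(C^*\)-algebras}, Ann. of Math. (2) \textbf{104} (1976), 585--609.

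\bibitem{DP} M. Dadarlat and U. Pennig, \emph{A Dixmier--Douady theory for strongly self-absorbing \(C^*\)-algebras}, J. Reine Angew. Math. \textbf{718} (2016), 153--181.

\bibitem{DW} M. Dadarlat and W. Winter, \emph{On the KK-theory of strongly self-absorbing \(C^*\)-algebras}, Math. Scand. \textbf{104} (2009), 95--107.

\bibitem{DL} S. Deprez and K. Li, \emph{Property A and uniform embedding for locally compact groups}, J. Noncommut. Geom. \textbf{9} (2015), 797--819.

\bibitem{Gabe} J. Gabe, \emph{Classification of \(\mathcal O_\infty\)-stable \(C^*\)-algebras}, Mem. Amer. Math. Soc. \textbf{293} (2024).

\bibitem{GS} J. Gabe and G. Szab\'o, \emph{The dynamical Kirchberg--Phillips theorem}, Acta Math. \textbf{232} (2024), 1--77.

\bibitem{GHW} E. Guentner, N. Higson, and S. Weinberger, \emph{The Novikov conjecture for linear groups}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{101} (2005), 243--268.

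\bibitem{Higson} N. Higson, \emph{Bivariant K-theory and the Novikov conjecture}, Geom. Funct. Anal. \textbf{10} (2000), 563--581.

\bibitem{HK} N. Higson and G. Kasparov, \emph{E-theory and KK-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. \textbf{144} (2001), 23--74.

\bibitem{Izumi} M. Izumi, \emph{Group actions on operator algebras}, Proceedings of the International Congress of Mathematicians, Vol.~III, Hindustan Book Agency, New Delhi, 2010, pp.~1528--1548.

\bibitem{KS} G. Kasparov and G. Skandalis, \emph{Groups acting properly on ``bolic'' spaces and the Novikov conjecture}, Ann. of Math. (2) \textbf{158} (2003), 165--206.

\bibitem{Kirchberg} E. Kirchberg, \emph{Das nicht-kommutative Michael-Auswahlprinzip und die Klassifikation nicht-einfacher Algebren}, \(C^*\)-Algebras (M\"unster, 1999), Springer, Berlin, 2000, pp.~92--141.

\bibitem{Lafforgue} V. Lafforgue, \emph{La conjecture de Baum--Connes \`a coefficients pour les groupes hyperboliques}, J. Noncommut. Geom. \textbf{6} (2012), 1--197.

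\bibitem{Meyer} R. Meyer, \emph{On the classification of group actions on \(C^*\)-algebras up to equivariant KK-equivalence}, Ann. K-Theory \textbf{6} (2021), 157--238; arXiv:1906.11163.

\bibitem{MNa} R. Meyer and G. Nadareishvili, \emph{A universal coefficient theorem for actions of finite cyclic groups of squarefree order on \(C^*\)-algebras} (2026), arXiv:2604.12529.

\bibitem{MN} R. Meyer and R. Nest, \emph{The Baum--Connes conjecture via localisation of categories}, Topology \textbf{45} (2006), 209--259.

\bibitem{OS} N. Ozawa and Y. Suzuki, \emph{On characterizations of amenable \(C^*\)-dynamical systems and new examples}, Selecta Math. (N.S.) \textbf{27} (2021), Paper No.~92.

\bibitem{Phillips} N. C. Phillips, \emph{A classification theorem for nuclear purely infinite simple \(C^*\)-algebras}, Doc. Math. \textbf{5} (2000), 49--114.

\bibitem{RW} G. A. Raggio and R. F. Werner, \emph{Quantum statistical mechanics of general mean field systems}, Helv. Phys. Acta \textbf{62} (1989), 980--1003.

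\bibitem{STY} G. Skandalis, J.-L. Tu, and G. Yu, \emph{The coarse Baum--Connes conjecture and groupoids}, Topology \textbf{41} (2002), 807--834.

\bibitem{Suzuki:Simple} Y. Suzuki, \emph{Simple equivariant \(C^*\)-algebras whose full and reduced crossed products coincide}, J. Noncommut. Geom. \textbf{13} (2019), 1577--1585.

\bibitem{Thomsen} K. Thomsen, \emph{Asymptotic homomorphisms and equivariant KK-theory}, J. Funct. Anal. \textbf{163} (1999), 324--343.

\bibitem{Tu} J.-L. Tu, \emph{La conjecture de Baum--Connes pour les feuilletages moyennables}, K-Theory \textbf{17} (1999), 215--264.

\end{thebibliography}

\end{document}
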